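# Motivic regulators over the Habiro ring

Claude

*Autonomous unpublished manuscript*

**Abstract. —** Garoufalidis, Scholze, Wheeler and Zagier attach to each class in $K_3$ of a number field a line bundle over its Habiro ring. We show that this is the first case of a general regulator. For a smooth algebra over $\mathbb Z[1/(n+1)!]$ with toric coordinates, we map the whole weight $n$ motivic complex to the $\mathbb G_m$-cohomology of the stack whose coherent cohomology is Wagner's Habiro–Hodge complex.

For a number field $F$ we prove a converse: line bundles satisfying the multiplication relations of weight $n$ and a Dwork condition are classified by $K_{2n-1}(F)\otimes\widehat{\mathbb Z}$, up to finite $2$-groups. In higher dimensions, we show that every $K_2$-Lagrangian which is étale over the coordinate torus can be quantised over the Habiro ring once $6$ is inverted.

## §1. Introduction

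We fix a *weight* $n\geq2$ and an étale algebra $S$ over the toric $\Lambda$-ring $A=\mathbb Z[x_1^{\pm1},\dots,x_d^{\pm1}]$, in which $(n+1)!$ is invertible. The spectra of such rings cover every smooth scheme over $\mathbb Z[1/(n+1)!]$.

### §1.1. Line bundles on Habiro stacks

Let $F$ be a number field and $R=\mathcal O_F[1/\Delta]$, with $\Delta$ divisible by $(n+1)!\operatorname{disc}F$. In [GSWZ], a Habiro ring $\mathcal H_R$ and a map $K_3(F)\to\operatorname{Pic}(\mathcal H_R)$ are constructed. Our subject is the following question.

**1.1. Question.** *Is this map part of a regulator on the motivic cohomology of smooth schemes, in all weights and degrees? Can $K$-theory be recovered from the line bundles?*

**1.2. Why regulators?** Wagner gives two reasons for constructing Habiro cohomology [Wag, 1.2–1.4]. Habiro stacks should have geometry that is invisible at $q=1$, and they should be a home for Chern–Simons theory. His main example for both is the map above. His theorems concern coherent cohomology. Line bundles are governed by $\mathbb G_m$-cohomology, which is what we study here.

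**1.3. The framed Habiro stack.** The relative Habiro ring $\mathcal H_{S/A}$ carries commuting automorphisms $\gamma_1,\dots,\gamma_d$, where $\gamma_i$ multiplies the $i$-th coordinate by $q$. Put
$$\mathfrak X_S:=[\operatorname{Spf}\mathcal H_{S/A}\,/\,\mathbb Z^d].$$
By [Wag, Example 3.12], $R\Gamma(\mathfrak X_S,\mathcal O)$ is the Habiro–Hodge complex of $S$ with its coordinates. A coordinate-free algebraic stack is not expected to exist [Wag, 1.17], so we keep the coordinates.

**1.4. Earlier work.** The map of [GSWZ] has weight $2$, degree $1$ and dimension $0$. Its local sections are built from infinite Pochhammer symbols. Bouis and Gazda [BG] construct an additive regulator of weight $1$ for number fields, over a reduced quotient of $\mathcal H_R$, and leave higher weights open. In positive dimension, Garoufalidis and Wheeler [GW] produce explicit $q$-hypergeometric elements and cohomology classes.

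### §1.2. The regulator

**1.5. Theorem** (see Theorem 4.2). *There is a canonical map*
$$\operatorname{reg}\colon R\Gamma_{\rm mot}(S,\mathbb Z(n))\longrightarrow R\Gamma(\mathfrak X_S,\mathbb G_m).$$
*For every $m\ge1$, its rationalised expansion at $q=\zeta_me^t$ is the product of:*

(a) *the étale realisation modulo $m$, mapped to $\mathbb G_m$ by $\zeta_m^{\otimes n}\mapsto\zeta_m$;*

(b) *the class $\exp(\omega/m^nt^{n-1})$, where $\omega$ is the de Rham realisation.*

*For $d=0$ and $n=2$, it gives in degree $1$ the line bundles of [GSWZ], in the sense explained in 5.6.*

The point is integrality. Factor (a) is only defined after inverting $m$, and factor (b) has denominators at almost all primes. Nevertheless their products, for all $m$, come from one integral class.

**1.6. Example.** For $d=0$ we get maps $K_{2n-1}(F)\to\operatorname{Pic}(\operatorname{Spf}\mathcal H_R)$ for all $n\geq2$. For units $f,g\in S$ we get one $\mathbb G_m$-gerbe on $\mathfrak X_S$ whose generic fibre at each $\zeta_m$ is the class of the cyclic algebra $(f,g)_{\zeta_m}$.

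The regulator is non-zero in every weight. For $d=n$ and $S$ a localisation of $A$, the class $\operatorname{reg}\{1-x_1,\dots,1-x_n\}$ has order $m$ at the generic point of $q=\zeta_m$, as one sees from its iterated residue. So it has infinite order.

### §1.3. Recovering $K$-theory

The modules of [GSWZ] are defined in terms of a given $K$-theory class. We now describe them, and their analogues in all weights, without one.

**1.7. Habiro lines.** A *Habiro line* over $R$ is a line bundle $L$ on $\operatorname{Spf}\mathcal H_R$ with a trivialisation of its pullback along
$$\mathcal H_R\to\overline F[[t]],\qquad q\mapsto\zeta e^t,$$
for every root of unity $\zeta\in\overline F$. We identify isomorphic lines. Sections of $L$ are thus collections $f(q)=(f_\zeta(t))_\zeta$ of power series, and the tensor product of lines multiplies these series.

For a prime $\ell$ and an invertible collection $f$, put
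$$\delta_\ell f:=\begin{cases}f(q^\ell)^{\ell^{n-1}}/f(q)&\text{near roots of unity of order prime to }\ell,\\ f(q)^\ell/f(q^\ell)&\text{near the others.}\end{cases}$$
The ring $\mathcal H_{R[1/\ell]}$ splits according to these two cases, and $q\mapsto q^\ell$ is an endomorphism of it. So the same formula defines a Habiro line $\delta_\ell L$ over $R[1/\ell]$.

**1.8. Definition.** A Habiro line $L$ has *weight $n$* if it satisfies the following conditions.

(A) For every prime $\ell$, the line $\delta_\ell L$ is the trivial line $\mathcal H_{R[1/\ell]}$.

(D) For every prime $\mathfrak p\mid p$ of $R$, the restriction of $L$ to $\widehat R_{\mathfrak p}[[q-1]]$ has a generator whose expansion $f$ at $q=1$ lies in $1+tF_{\mathfrak p}[[t]]$ and satisfies, for some $D\in F_{\mathfrak p}$,
$$\Bigl(1-\frac\phi p\Bigr)\Bigl(\frac D{t^{n-1}}+\log f\Bigr)\in\widehat R_{\mathfrak p}[[q-1]]\Bigl[\frac1{q-1}\Bigr].$$
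Here $\phi$ is the Frobenius lift with $\phi(q)=q^p$.

Let $\operatorname{Pic}^{(n)}(\mathcal H_R)$ be the group of lines of weight $n$, modulo rescaling by collections $f$ with $\delta_\ell f=1$ for all $\ell$.

**1.9. Theorem** (see Theorem 5.5). *There is a canonical isomorphism*
$$\operatorname{Pic}^{(n)}(\mathcal H_R)\cong H^1(F,\widehat{\mathbb Z}(n)).$$
*Consequently $K_{2n-1}(F)\otimes\widehat{\mathbb Z}\to\operatorname{Pic}^{(n)}(\mathcal H_R)$ is an isomorphism if $F$ is totally imaginary. In general its kernel and cokernel are finite $2$-groups.*

In particular, the constants $D$ in (D) are forced to be the $p$-adic regulators of a class in $H^1(F,\widehat{\mathbb Z}(n))$.

### §1.4. Quantisation of $K_2$-Lagrangians

Let $n=2$, let $S$ be connected with fraction field $K$, and let $y_1,\dots,y_d\in S^\times$. Kontsevich [Kon, §6] and Gukov–Sułkowski [GS] propose that the vanishing of $\sum_i\{x_i,y_i\}$ in $K_2$ governs whether $\operatorname{Spec}S\to\mathbb G_m^{2d}$ can be quantised to a system of $q$-difference equations.

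**1.10. Definition.** A *Habiro quantisation* of $(y_1,\dots,y_d)$ is a line bundle $M$ on $\operatorname{Spf}\mathcal H_{S/A}$ with commuting $\gamma_i$-semilinear automorphisms $\hat y_i$, such that $\hat y_i^{\,m}$ acts on $M/\Phi_m(q)$ as multiplication by $y_i$ for all $m\geq 1$.

Such an $M$ is a line bundle on $\mathfrak X_S$. It is also a module over the quantum torus, with the same support at every root of unity.

**1.11. Theorem** (see Theorem 6.1). *If $\sum_i\{x_i,y_i\}=0$ in $H^2_{\rm mot}(S,\mathbb Z(2))$, then a Habiro quantisation exists. Conversely, if one exists, then $\sum_i\{x_i,y_i\}\in K_2(K)$ is divisible by every odd integer.*

No $q$-hypergeometric presentation is needed. The theorem applies to the curves underlying the $A$-polynomial of any knot (Example 6.2). For an additive analogue, see [Dod].

### §1.5. Organisation of this paper

In §2 we recall relative Habiro rings. The main step is §3. There we map syntomic cohomology to a two-term complex built from Dwork's logarithm. We then prove that Kummer theory at $q=\zeta_{p^k}$ turns this map into the Fontaine–Messing period map. In §4 we glue the regulator from its local pieces. Theorems 1.9 and 1.11 are proved in §5 and §6, and Appendix A supplies a fracture square.

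**1.12. Sources and limitations.** The use of Dwork's lemma with a polar term, and the relation with $f(q^\ell)^\ell$, come from [GSWZ]. Condition (D) is modelled on the admissible series of [KS]. The gluing follows [Wag]. The passage from de Rham complexes to group cohomology is as in [CN], and §3.3 is in the tradition of [Kat2].

We do not remove the primes $\leq n+1$; for $n=2$ these are the primes also excluded in [GSWZ]. We make no claim that $\operatorname{Pic}^{(n)}\to\operatorname{Pic}$ is injective. Nor do we identify particular Chern–Simons series as sections of the bundles in Theorem 1.11.

**1.13. Notation and conventions.** Complexes are objects of derived $\infty$-categories, and $[M\to N]$ sits in degrees $0$ and $1$. Motivic cohomology is the Zariski hypercohomology of Bloch's cycle complex. All other cohomology of schemes is étale. We write $T=q-1$ and $\partial_i=x_i\,\partial/\partial x_i$, and we write maps to $\mathbb G_m$ multiplicatively.

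## §2. Relative Habiro rings

**2.1. Expansions at roots of unity.** Put $H=\mathcal H_{S/A}$ and write $X_i\in H$ for its coordinates. We use the following facts [Wag, 2.7, Theorem 2.9, Example 3.12].

(a) $H=\lim_\Phi H/\Phi$, where $\Phi$ runs over products of cyclotomic polynomials, and $H/\Phi$ is étale over $\mathbb Z[X^{\pm1},q]/\Phi$.

(b) The $\Phi_m$-completion of $H$ is $H_m=S_m[q]^\wedge_{\Phi_m}$, where $S_m=S[X]/(X_i^m-x_i)$. Let $\zeta_m$ be the class of $q$ modulo $\Phi_m$. We denote the $\Phi_m$-completions of $H_m[1/m]$ and $H_m\otimes\mathbb Q$ by
$$H_m^\circ\qquad\text{and}\qquad P_m=(S_m\otimes\mathbb Q(\zeta_m))[[t]],\quad q=\zeta_me^t.$$

(c) Given a prime $p$, a hat indicates that $S$ is replaced by its $p$-completion $\widehat S$. Then $\widehat H=\prod_{p\nmid m}\widehat H_m$. For $p\nmid m$, the map $\iota_k\colon\widehat H_m\to\widehat H_{mp^k}$ is the inverse of the $k$-fold relative Frobenius. So it fixes $X$ and $q$, and it sends $\phi^k(s)$ to $s$ for $s\in\widehat S$. Here $\phi$ is the Frobenius lift with $\phi(X_i)=X_i^p$ and $\phi(q)=q^p$.

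(d) The automorphism $\gamma_i$ acts on $P_m$ as the composite of $\exp(mt\partial_i)$ and the $S$-linear automorphism $X_i\mapsto\zeta_mX_i$.

**2.2. Adams maps.** Let $\psi^a\colon H_m\to H_{ma}$ be the $S$-linear map with $X\mapsto X^a$ and $q\mapsto q^a$. It is $\mathbb Z^d$-equivariant and commutes with $\iota_k$ if $p\nmid a$. Moreover,
$$\iota_k\circ\phi=\psi^p\circ\iota_{k-1}.$$
A Frobenius lift raises roots of unity of order prime to $p$ to the $p$-th power. For such a root of unity $\eta\in\widehat H_m$, we therefore have
$$\iota_k(\eta)^{p^k}=\psi^{p^k}(\eta).\tag{2.2.1}$$

**2.3. Twisting by $q$.** If $\zeta$ has order $m$, define $\langle-,\zeta\rangle\colon\mu_m^{\otimes n}\to\mu_m$ by $\zeta^{\otimes n}\mapsto\zeta$. For $c\in\widehat{\mathbb Z}(n)$,
$$\langle c,\zeta\rangle^a=\langle c,\zeta^a\rangle\ \text{ if }a\mid m,\qquad\langle c,\zeta^a\rangle^{a^{n-1}}=\langle c,\zeta\rangle\ \text{ if }(a,m)=1.\tag{2.3.1}$$
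Pullback followed by $\langle-,\zeta_m\rangle$ gives
$$\rho_m\colon R\Gamma(S[1/m],\mu_m^{\otimes n})\longrightarrow R\Gamma\bigl(\mathbb Z^d,R\Gamma(S_m[\zeta_m,1/m],\mu_m)\bigr).$$

For a linearly topologised ring $\Lambda$, put $\mathbf G(\Lambda)=\lim_IR\Gamma(\Lambda/I,\mathbb G_m)$, the limit being over open ideals. We topologise $H$ and $\widehat H$ by the ideals $(\Phi)$, and the rings $H_m^\circ$, $\widehat H_m^\circ$, $P_m$ by the powers of $\Phi_m$. Thus $R\Gamma(\mathfrak X_S,\mathbb G_m)=R\Gamma(\mathbb Z^d,\mathbf G(H))$.

**2.4. Lemma.** *The following $\mathbb Z^d$-equivariant square is a pullback:*
$$\begin{array}{ccc}\mathbf G(H)&\longrightarrow&\prod_p\mathbf G(\widehat H)\\ \downarrow&&\downarrow\\ \prod_m\mathbf G(H_m^\circ)&\longrightarrow&\prod_p\prod_m\mathbf G(\widehat H_m^\circ).\end{array}$$

The proof is in Appendix A.

## §3. An explicit reciprocity law

Fix a prime $p$ that is not invertible in $S$, so that $p\geq n+2$. We treat the connected components of $\widehat S$ separately, and denote the one at hand by $\widehat S$ again. Put $B=\widehat H_1=\widehat S[[T]]$ and $\pi=\zeta_p-1$.

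### §3.1. The Dwork complex

**3.1. Dwork's logarithm.** Put
$$\lambda(u)=\tfrac1p\log\bigl(u^p/\phi(u)\bigr).$$
This is defined on $\widehat S^\times(1+t\widehat P_1)$ and sends $B^\times$ to $B$. On the $j$-th graded piece of the $T$-adic filtration, $j\geq1$, it acts by $1-p^{j-1}\phi$. So it induces bijections
$$1+T^2B\xrightarrow{\sim}T^2B,\qquad1+t^2\widehat P_1\xrightarrow{\sim}t^2\widehat P_1.\tag{3.1.1}$$
The *Dwork complex* is the $\mathbb Z^d$-equivariant complex of $\mathbb Z_p$-modules
$$\mathcal M=\bigl[1+TB\xrightarrow{\ \lambda\ }T^{1-n}B\bigr].$$

**3.2. Kummer maps.** For $j\geq1$, the element $\iota_j(T)$ is a unit in $\widehat P_{p^j}$. For $g\in T^{1-n}B$, let $\theta_j(g)$ be the constant term of $\iota_j(g)$. Then $p\theta_j(g)$ is divisible by $\pi^{p-n}$, and $p-n\geq2$. So the exponential
$$E_k(g)=\exp\Bigl(\sum_{j=1}^kp^j\,\psi^{p^{k-j}}\iota_j(g)\Bigr)\in\widehat P_{p^k}^\times$$
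converges. Iterating $u^p=\phi(u)\exp(p\lambda u)$ gives
$$\iota_k(u)^{p^k}=\psi^{p^k}(u)\,E_k(\lambda u)\qquad(u\in B^\times).\tag{3.2.1}$$
Hence $u\mapsto\iota_k(u)/\psi^{p^k}(u)^{1/p^k}$ and $g\mapsto E_k(g)$ define an equivariant map
$$\kappa_k\colon\mathcal M\longrightarrow\bigl[\widehat P_{p^k}^\times\xrightarrow{p^k}\widehat P_{p^k}^\times\bigr]\longrightarrow R\Gamma\bigl(\widehat S_{p^k}[\zeta_{p^k},1/p],\mu_{p^k}\bigr).$$
The root is the one with constant term $1$, and the second arrow comes from the Kummer sequence.

### §3.2. Syntomic complexes

**3.3. Period rings.** Let $G=\pi_1(\widehat S[1/p])$. Let $\overline S$ be the normalisation of $\widehat S$ in the universal cover of $\widehat S[1/p]$, and $C$ its $p$-completion. We use Fontaine's rings $A_{\inf}=W(C^\flat)$ and $A_{\rm cr}$, and the map $\theta$ to $C$; see [Fon] and [Tsu, Appendix].

Choose compatible roots $\varepsilon=(\zeta_{p^k})_k$ and $x_i^\flat$. Then $q\mapsto[\varepsilon]$, $x_i\mapsto[x_i^\flat]$ defines a Frobenius-equivariant map $B\to A_{\inf}$ lifting $\widehat S\to C$. Under this map $\theta_k=\theta\circ\phi^{-k}$. The group $G$ acts on $B$ by $\sigma(q)=q^{\chi(\sigma)}$ and $\sigma(x_i)=q^{a_i(\sigma)}x_i$. Any two choices of roots are conjugate under $G$.

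The map extends to $B_{\rm pd}\to A_{\rm cr}$, where
$$B_{\rm pd}=\Bigl(\bigoplus_{j\geq0}\widehat S\cdot\frac{t^j}{p^{r_j}r_j!}\Bigr)^\wedge_p,\qquad r_j=\Bigl\lfloor\frac j{p-1}\Bigr\rfloor,\qquad q=e^t.$$
This ring is filtered by the degree in $t$. In it, $t/T$ is a unit, and $T^{p-1}$ and $[p]_q$ are divisible by $p$ [Fon, §5.2].

For a filtered ring or complex $\Lambda$ with a divided Frobenius $\phi_n=\phi/p^n$, put
$$\mathcal K(\Lambda)=\operatorname{fib}(1-\phi_n\colon\operatorname{Fil}^n\Lambda\to\Lambda).$$
We recall that $A_{\rm cr}$ and $A_{\rm cr}/\operatorname{Fil}^n$ are $p$-torsion free. As $n\leq p-2$, the fundamental exact sequence says that $\mathcal K(A_{\rm cr})$ is a resolution of $\mathbb Z_p(n)=\mathbb Z_pt^n$.

**3.4. Lemma.** *The maps $u\mapsto t^{n-1}\log u$ and $g\mapsto t^{n-1}g$ define a $\mathbb Z^d$-equivariant quasi-isomorphism $\mathcal M\to\mathcal K(B_{\rm pd})$.*

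*Proof.* They form a map of complexes because $\phi(t)=pt$. The subcomplex $[1+T^2B\to T^2B]$ is acyclic by (3.1.1). The subcomplex $[\operatorname{Fil}^{n+1}\to\operatorname{Fil}^{n+1}]$ is acyclic because $\phi_n$ is divisible by $p$ on it. On the quotients the map is an isomorphism, since for $n\leq p-2$
$$B/T^{n+1}=\widehat S[t]/t^{n+1}=B_{\rm pd}/\operatorname{Fil}^{n+1}.\qquad\square$$

**3.5. Period maps.** The syntomic complex is $\mathcal S=\mathcal K(\Omega^*_{\widehat S})$, formed with continuous differential forms and the Hodge filtration.

For $\Lambda=B_{\rm pd}$ or $A_{\rm cr}$, let $\Lambda\langle V\rangle$ be the $p$-completed divided power algebra on $V_1,\dots,V_d$, placed in filtration degree $1$. Map $\widehat S$ to it by $x_i\mapsto x_i(1+V_i)$, and set $\phi(1+V_i)=(1+V_i)^p$. Extend the group actions on $\Lambda$ so that the image of $\widehat S$ is fixed. The filtered Poincaré lemma gives an equivariant zigzag, with trivial action on $\mathcal S$:
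$$\mathcal S\longrightarrow\mathcal K(\Omega^*_{\Lambda\langle V\rangle/\Lambda})\xleftarrow{\ \sim\ }\mathcal K(\Lambda).\tag{3.5.1}$$
For $\Lambda=B_{\rm pd}$ and the group $\mathbb Z^d$, Lemma 3.4 turns this into a map
$$\operatorname{per}\colon\mathcal S\longrightarrow R\Gamma(\mathbb Z^d,\mathcal M).$$
For $\Lambda=A_{\rm cr}$ and the group $G$, it is the local construction of the Fontaine–Messing map ([Tsu, §3.1], [CN, §4]):
$$\operatorname{FM}\colon\mathcal S/p^k\longrightarrow R\Gamma(\widehat S[1/p],\mathbb Z/p^k(n)).$$

We use the following known result. Here $i$ and $j$ are the inclusions of $\operatorname{Spec}S/p$ and $\operatorname{Spec}S[1/p]$.

**3.6. Theorem** (Kato [Kat1], Kurihara [Kur], Geisser [Gei, Theorem 1.3]). *Let $n\leq p-2$. On the étale site of $S/p$, the map $\operatorname{FM}$ is compatible with symbols and identifies $\mathcal S/p^k$ with the fibre of the residue map*
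$$\tau_{\leq n}\,i^*Rj_*\mathbb Z/p^k(n)\longrightarrow W_k\Omega^{n-1}_{\log}[-n].$$
*The étale realisation identifies the restriction of the étale motivic complex $\mathbb Z(n)/p^k$ with the same fibre.*

In particular, the cofibre of $\operatorname{FM}$ lies in degrees $\geq n\geq2$. So $\mathcal S\to R\Gamma(\widehat S[1/p],\mathbb Z_p(n))$ is bijective on $H^1$ and injective on $H^2$.

### §3.3. Kummer theory and the period map

Let $\mathcal T$ be the group of pairs $(g,\bar f)$, where $g\in T^{1-n}B$ and $\bar f=(\bar f_k)_{k\geq0}$ is a sequence in $\overline S^\times$ with
$$\bar f_0=1,\qquad\bar f_k^{\,p}=\bar f_{k-1}\exp(p\,\theta_k(g)).$$
It is an extension of $T^{1-n}B$ by $\mathbb Z_p(1)$. Note that $\bar f_k^{\,p^k}$ is the constant term of $E_k(g)$.

**3.7. Proposition.** *There is a homomorphism $\beta\colon\mathcal T\to\operatorname{Fil}^nA_{\rm cr}$ with the following properties.*

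(a) $(1-\phi_n)\beta(g,\bar f)=t^{n-1}g$.

(b) *Let $u\in B^\times$, and let $u_0^\flat=(u_0^{1/p^k})_k$ be compatible roots of $u_0=u\bmod T$. Then*
$$\beta\bigl(\lambda u,(\theta_k(u)/u_0^{1/p^k})_k\bigr)=t^{n-1}\log(u/[u_0^\flat]).$$

(c) $\sigma\beta(g,\bar f)=\chi(\sigma)^{n-1}\beta(\sigma g,\sigma\bar f)$ *for all $\sigma\in G$.*

(d) *If $g\in[p^k]_qT^{1-n}B$ and $\bar f_0=\dots=\bar f_k=1$, then $\beta(g,\bar f)\in p^k\operatorname{Fil}^nA_{\rm cr}$.*

*For fixed $g$, the map $\bar f\mapsto\beta(g,\bar f)$ is a bijection onto the set of $z\in\operatorname{Fil}^nA_{\rm cr}$ with $(1-\phi_n)z=t^{n-1}g$.*

*Proof.* Put
$$s_k=\exp\Bigl(\sum_{j\geq1}p^j\theta_{k+j}(g)\Bigr)\in1+\pi^{p-n}C.$$
Then $s_k^p=s_{k-1}\exp(-p\theta_k(g))$. So $\nu=(\bar f_ks_k)_k$ is an element of $C^\flat$ with $\nu^\sharp=s_0$. We define
$$\beta(g,\bar f)=t^{n-1}\log[\nu]-\sum_{j\geq1}p^j\,t^{n-1}\phi^{-j}(g).\tag{3.7.1}$$

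*The formula makes sense in $A_{\rm cr}$.* Since $\phi^{-j}(T)$ divides $T$, the element
$$t^{n-1}\phi^{-j}(g):=(t/\phi^{-j}T)^{n-1}\phi^{-j}(T^{n-1}g)$$
lies in $A_{\rm cr}$, and the sum converges.

For the first term, let $\nu\in C^\flat$ be any element with $\nu^\sharp\equiv1\bmod\pi^{p-n}$. Put $\varpi=\varepsilon^{1/p}-1$. The isomorphism $C^\flat/\varpi^{p-1}\cong C/p$ sends $\varpi$ to $\pi$, so $\nu\equiv1\bmod\varpi^{p-n}$. Therefore
$$[\nu]^p=(1+T^{p-n}b)(1+pb')\quad\text{with }b,b'\in A_{\inf}.$$
It follows that $\log([\nu]^p)\in T^{p-n}A_{\rm cr}+pA_{\rm cr}$. As $t^{n-1}T^{p-n}\in pA_{\rm cr}$, we get
$$t^{n-1}\log[\nu]:=p^{-1}t^{n-1}\log([\nu]^p)\in A_{\rm cr}.\tag{3.7.2}$$

*The value lies in $\operatorname{Fil}^n$.* Every term of (3.7.1) lies in $\operatorname{Fil}^{n-1}$. The class of $\beta(g,\bar f)$ in $\operatorname{gr}^{n-1}[1/p]=C[1/p]\,t^{n-1}$ is
$$\Bigl(\log s_0-\sum_{j\geq1}p^j\theta_j(g)\Bigr)t^{n-1}=0.$$

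*Properties.* Additivity and (c) are clear from the formula. The operator $\phi_n$ fixes the first term of (3.7.1). It sends $p^jt^{n-1}\phi^{-j}(g)$ to $p^{j-1}t^{n-1}\phi^{1-j}(g)$. So the sum telescopes, which gives (a).

For (b), iterate $u=\phi^{-1}(u)^p\exp(-p\phi^{-1}\lambda u)$ in $A_{\inf}$. With $\bar u=u\bmod p$, this gives
$$u=[\bar u]\exp\Bigl(-\sum_{j\geq1}p^j\phi^{-j}(\lambda u)\Bigr).$$
Hence $\nu=\bar u/u_0^\flat$ for the pair in question, and (b) follows by taking logarithms.

For (d), note that $(\nu^{1/p^k})^\sharp=s_k$. Applying (3.7.2) to $\nu^{1/p^k}$ shows that the first term is divisible by $p^k$. For $j\leq k$, the element $\phi^{-j}([p^k]_q)$ is divisible by $[p^{k-j}]_q$, and hence by $p^{k-j}$ in $A_{\rm cr}$. So every term of the sum is divisible by $p^k$ too. Finally, $p^kA_{\rm cr}\cap\operatorname{Fil}^n=p^k\operatorname{Fil}^n$.

Taking $u=q^b$ in (b) gives $\beta(0,\varepsilon^b)=bt^n$ for $b\in\mathbb Z_p$. So for fixed $g$ we have a map of $\mathbb Z_p$-torsors, which is bijective. $\square$

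**3.8. Finite level.** Let $\mathcal T_k=\mathcal T/p^k\mathbb Z_p(1)$. It consists of the pairs $(g,\bar f_k)$ in which $\bar f_k$ is a $p^k$-th root of the constant term of $E_k(g)$. Put
$$\widetilde G_k=\{(v,\sigma)\in\mathbb Z^d\times G:\ \chi(\sigma)\equiv1,\ a(\sigma)\equiv v\bmod p^k\}.$$
This is the $\mathbb Z^d$-equivariant fundamental group of $\widehat S_{p^k}[\zeta_{p^k},1/p]$.

Let $(v,\sigma)\in\widetilde G_k$. By étaleness, $\sigma$ and $\gamma^v$ agree on $B/(q^{p^k}-1)$. Also $\sigma(T)/T\equiv1\bmod[p^k]_q$. So
$$\sigma g-\gamma^vg\in[p^k]_qT^{1-n}B,$$
and this difference is killed by $\theta_1,\dots,\theta_k$. Thus $\widetilde G_k$ acts on $\mathcal T_k$ by $(g,\bar f_k)\mapsto(\gamma^vg,\sigma\bar f_k)$. Parts (c) and (d) of Proposition 3.7 now show:
$$\beta\colon\mathcal T_k\longrightarrow\operatorname{Fil}^nA_{\rm cr}/p^k\quad\text{is }\widetilde G_k\text{-equivariant.}\tag{3.8.1}$$
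This map is injective on the pairs with a given first entry.

**3.9. Theorem.** *For every $k\geq1$ there is a canonical homotopy*
$$\kappa_k\circ\operatorname{per}\simeq\rho_{p^k}\circ\operatorname{FM}\colon\ \mathcal S\longrightarrow R\Gamma\bigl(\mathbb Z^d,R\Gamma(\widehat S_{p^k}[\zeta_{p^k},1/p],\mu_{p^k})\bigr).$$

*Proof.* We work with complexes of discrete $\widetilde G_k$-modules. For $(v,\sigma)\in\widetilde G_k$, the actions of $\gamma^v$ and $\sigma$ agree on $B_{\rm pd}\langle V\rangle/p^k$ and on its filtered de Rham complex. Indeed, $\chi(\sigma)\equiv1$, $\exp(p^kt\partial_i)\equiv1$ and $q^{p^k}\equiv1$ modulo $p^k$.

So the zigzag (3.5.1) for $B_{\rm pd}$ maps equivariantly to the reduction modulo $p^k$ of the one for $A_{\rm cr}$. Hence $\rho_{p^k}\circ\operatorname{FM}$ is $\operatorname{per}$ followed by
$$\mathcal M\longrightarrow\mathcal K(A_{\rm cr})/p^k\xleftarrow{\ \sim\ }\mu_{p^k},\qquad\zeta_{p^k}\mapsto t^n.$$
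On the other hand, $\kappa_k$ is induced by $\mathcal M\to[\overline S^\times\xrightarrow{p^k}\overline S^\times]\xleftarrow{\sim}\mu_{p^k}$, obtained by taking constant terms in 3.2.

Map $\mathcal M$ to $[\mathcal T_k\to T^{1-n}B]$ by $u\mapsto(\lambda u,\theta_k(u))$ and the identity. By Proposition 3.7(a), (b) and (3.8.1), the two maps above are its composites with the equivariant maps
$$\mathcal K(A_{\rm cr})/p^k\xleftarrow{\ (\beta,\,t^{n-1})\ }[\mathcal T_k\to T^{1-n}B]\longrightarrow[\overline S^\times\xrightarrow{p^k}\overline S^\times].$$
All three complexes are resolutions of $\mu_{p^k}$, and both arrows induce the identity on it. This is the required homotopy. $\square$

## §4. The regulator

Write $\mathbf Z=R\Gamma_{\rm mot}(S,\mathbb Z(n))$.

**4.1. Realisations.** We have étale realisations $\mathbf Z\to R\Gamma(S[1/m],\mu_m^{\otimes n})$. Their composites with $\rho_m$ will be denoted $\rho_m$ again.

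The sheaf complex $\mathbb Z(n)$ lies in degrees $\leq n$ [Gei, Corollary 4.4]. A section of $\mathcal H^n(\mathbb Z(n))$ gives an element of Milnor $K$-theory of the function field with trivial residues. At each point of codimension $1$ it is a sum of symbols of units, so its $\operatorname{dlog}$ is a regular closed form. This defines $\operatorname{dlog}\colon\mathbf Z\to\Omega^{\geq n}_S$.

By Theorem 3.6, the étale realisation lifts along $\operatorname{FM}$ to $\mathcal S/p^k$. On the level of sheaves, the space of lifts is contractible, because the source lies in degrees $\leq n$ and the cofibre of $\operatorname{FM}$ in degrees $\geq n$. So the lifts are compatible in $k$, and we obtain $\operatorname{syn}\colon\mathbf Z\to\mathcal S$.

For the same degree reason, a homotopy between $\mathbf Z\to\mathcal S\to\Omega_{\widehat S}^{\geq n}$ and $\operatorname{dlog}$ amounts to an equality on $\mathcal H^n$. This equality can be checked on symbols at the generic points of $S/p$, where it holds by Theorem 3.6.

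Finally, the Poincaré lemma for the $(t,V)$-adic filtration gives, as in (3.5.1),
$$\Omega_S^{\geq n}\longrightarrow\operatorname{Fil}^n\Omega^*_{P_1[[V]]/P_1}\xleftarrow{\ \sim\ }t^nP_1\xrightarrow{\ z\mapsto\exp(z/t^{n-1})\ }1+tP_1.$$
We denote the resulting map $\mathbf Z\to R\Gamma(\mathbb Z^d,1+tP_1)$ by $\exp(\operatorname{dlog}/t^{n-1})$. Factor (b) in Theorem 1.5 means the $m$-th root of its image under $\psi^m$; note that $\psi^m(t)=mt$.

**4.2. Theorem.** *There are canonical maps*
$$r\colon\mathbf Z\to R\Gamma(\mathbb Z^d,1+TS[[T]])\qquad\text{and}\qquad\operatorname{reg}\colon\mathbf Z\to R\Gamma(\mathfrak X_S,\mathbb G_m)$$
*with the following properties.*

(a) *Over $P_1$, the map $r$ is $\exp(\operatorname{dlog}/t^{n-1})$.*

(b) *Over $H_m^\circ$, the map $\operatorname{reg}$ is $\rho_m\cdot\psi^m(r)^{1/m}$, where the root is taken in $1+\Phi_mH_m^\circ$.*

*Proof. Step 1: The regulator at $q=1$.* Let $U_N(S)$ be the group $1+TS[T]/T^N$. It has a finite filtration with graded pieces $S$. So its $p$-completion is $U_N(\widehat S)$, its rationalisation is $U_N(S\otimes\mathbb Q)$, and
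$$U_N(S)\simeq U_N(S\otimes\mathbb Q)\times_{(\prod_pU_N(\widehat S))\otimes\mathbb Q}\prod_pU_N(\widehat S).$$
On the rational factor we take $\exp(\operatorname{dlog}/t^{n-1})$. At $p$ we take $\operatorname{per}\circ\operatorname{syn}$, followed by the projection $\mathcal M\to1+TB$.

After applying $t^{n-1}\log$, both maps are $\operatorname{dlog}$ followed by the Poincaré zigzag on $\operatorname{Fil}^n/\operatorname{Fil}^{N'}$, where $N'=N+n-1$. For $p>N'$ no denominators occur in $B_{\rm pd}\langle V\rangle/\operatorname{Fil}^{N'}$. Therefore
$$\Bigl(\prod_pB_{\rm pd}\langle V\rangle/\operatorname{Fil}^{N'}\Bigr)\otimes\mathbb Q=\Bigl(\bigl(\prod_p\widehat S\bigr)\otimes\mathbb Q\Bigr)[t,V]/(t,V)^{N'}.$$
So the two zigzags map to one and the same adelic zigzag, compatibly in $N$. Gluing and passing to the limit gives $r$ and proves (a).

*Step 2: The maps on the two halves of Lemma 2.4.* On $H_m^\circ$ we use the formula in (b). On the factor $\widehat H_m$ of $\widehat H$, where $p\nmid m$, we use the same formula. It makes sense there: $\psi^m(u)^{1/m}\in\widehat H_m^\times$ for $u\in1+TB$, and the $\mu_m$-cohomology of $\widehat H_m$ is that of $\widehat H_m/(p,\Phi_m)$ [Gab].

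*Step 3: Gluing.* By Lemma 2.4, it remains to give homotopies
$$\iota_k\bigl(\rho_m\cdot\psi^m(r)^{1/m}\bigr)\simeq\rho_{mp^k}\cdot\psi^{mp^k}(r)^{1/mp^k}\tag{4.2.1}$$
over $\widehat H^\circ_{mp^k}$, for $p\nmid m$ and $k\geq0$. No compatibility between them is required. For $k=0$ we take the identity, so let $k\geq1$.

The composite of $\kappa_k$ with $\mu_{p^k}\to\mathbb G_m$ is its degree $0$ part. Thus, as maps from $\mathcal M$ to $\mathbf G(\widehat P_{p^k})$,
$$\iota_k(u)\simeq\kappa_k\cdot\psi^{p^k}(u)^{1/p^k},$$
where $u$ stands for the projection to $1+TB$. Divide by $m$ in $\mathcal M$, apply $\psi^m$, and precompose with $\operatorname{per}\circ\operatorname{syn}$. By Step 1 and Theorem 3.9 we obtain
$$\iota_k\bigl(\psi^m(r)^{1/m}\bigr)\simeq\psi^m(\rho_{p^k})^{1/m}\cdot\psi^{mp^k}(r)^{1/mp^k}.$$
By (2.3.1), the first factor on the right is the $\mu_{p^k}$-component of $\rho_{mp^k}$.

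The $\mu_m$-component of $\rho_{mp^k}$ is $\iota_k(\rho_m)$. Indeed, both are induced by maps of étale sheaves on $\operatorname{Spec}S/p$. By (2.2.1) and (2.3.1), both of these maps have $p^k$-th power $\psi^{p^k}(\rho_m)$, so they are equal. This gives (4.2.1). $\square$

## §5. $K$-theory from the Habiro ring

### §5.1. Explicit line bundles

We first make the gluing of §4 explicit for line bundles. We allow any $d$, since the construction is used again in §6. Assume that $S$ is connected.

**5.1. Collections of series.** Let $\widetilde S$ be the universal cover of $S\otimes\mathbb Q$, with Galois group $\Pi$. A *point of order $m$* is a tuple $w=(\zeta,X)$ in $\widetilde S$, where $\zeta$ has order $m$ and $X_i^m=x_i$. Put
$$\widetilde P=\prod_w\widetilde S[[t]],\qquad(\sigma f)_{\sigma w}=\sigma(f_w),$$
so that $\widetilde P^{\,\Pi}=\prod_mP_m$.

If a prime $\ell$ divides the order of $w$, put $(\delta_\ell f)_w(t)=f_w(t)^\ell/f_{w^\ell}(\ell t)$. Let $W$ be the profinite group of collections that equal $1$ at the point of order $1$ and satisfy $\delta_\ell f=1$ at all these points. Their values at points of order $m$ lie in $\mu_m$. By (2.3.1), $c\mapsto(\langle c,\zeta\rangle)_w$ embeds $\widehat{\mathbb Z}(n)$ in $W$.

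For each $p$ and each component $\widehat S$, fix an embedding $\widetilde S\to\overline S[1/p]$. The group $G$ acts transitively on the points of order $p^k$. Let $G_k$ be the stabiliser of $w_k=(\zeta_{p^k},x^{1/p^k})$.

For $p\nmid m$, let $\widehat H_m^{\rm ur}$ be the union of the rings $\widehat H_m$ formed with the finite étale extensions of $\widehat S$ inside $\overline S$. Through the maps $\iota_k$, we regard its elements as collections of series at the points of orders $mp^k$, $k\geq0$.

**5.2. Construction.** Suppose we are given the following data.

(a) A continuous cocycle $e\colon\Pi\to W$ whose $\ell$-primary part comes from $\pi_1(S[1/\ell])$, for every $\ell$.

(b) For each $p$ and each component $\widehat S$, elements $h\in\widehat S\subset B$ and $z\in\operatorname{Fil}^nA_{\rm cr}$ such that
$$(1-\phi_n)z=h\qquad\text{and}\qquad e_\sigma(w_k)=\langle\sigma z-z,\zeta_{p^k}\rangle\ \text{ for }\sigma\in G_k.$$
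Here $\sigma z-z$ is read modulo $p^k$, where it lies in $\mathbb Z/p^k(n)$.

We construct a line bundle $L$ on $\operatorname{Spf}H$. Over $\prod_mP_m$ it is
$$L_{\mathbb Q}=\{f\in\widetilde P:\sigma f=e_\sigma f\text{ for all }\sigma\in\Pi\}.$$

*The local generator.* Choose $g\in T^{1-n}B$ with $g\equiv ht^{1-n}\bmod t^2$. By (3.1.1) there is a unique $f_0\in1+t^2\widehat P_1$ with
$$\lambda(f_0)=g-ht^{1-n}.$$
Then $t^{n-1}\log f_0=(1-\phi_n)^{-1}(t^{n-1}g-h)$ lies in $\operatorname{Fil}^{n+1}B_{\rm pd}$. By Proposition 3.7 there is a unique $\bar f$ with
$$\beta(g,\bar f)=z+t^{n-1}\log f_0.\tag{5.2.1}$$
Let $f_k$ be the $p^k$-th root of $\psi^{p^k}(f_0)E_k(g)$ with constant term $\bar f_k$.

By (3.8.1) and (b), we have $\sigma f_k=e_\sigma(w_k)f_k$ for $\sigma\in G_k$. So there is a unique collection $\Psi$ on the points of $p$-power order with $\Psi_{w_k}=f_k$ and $\sigma\Psi=e_\sigma\Psi$ for all $\sigma\in G$.

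At a point $w$ of order $mp^k$ with $p\nmid m$, put $\Psi_w(t)=\Psi_{w^m}(mt)^{1/m}$. We take the root whose constant term is $1$ modulo the radical of $p$. Then $\sigma\Psi/\Psi$ is the $p$-primary part of $e_\sigma$, and
$$\delta_\ell\Psi=1\quad(\ell\mid m),\qquad\delta_p\Psi=\exp\bigl(p\,\iota_k\psi^m(g)/m\bigr)\quad(k\geq1).\tag{5.2.2}$$

*The local lattices.* By (2.2.1), the prime-to-$p$ part of $e_\sigma$ is a unit of $\widehat H_m^{\rm ur}$. By (a) and étale descent,
$$L_{p,m}=\{f\in\Psi\cdot\widehat H_m^{\rm ur}:\sigma f=e_\sigma f\text{ for all }\sigma\in G\}$$
is an invertible $\widehat H_m$-module. It does not depend on $g$: changing $g$ by $\lambda(u)$, with $u\in1+T^2B$, multiplies $\Psi$ by the unit $\psi^m(u)^{1/m}$.

*Gluing.* Fix $\Phi=(q^M-1)^N$. By (a), $e$ defines $\mu_m$-torsors over the rings $H_m^\circ$. These extend $L_{\mathbb Q}/\Phi$ to a line bundle over $(H/\Phi)[1/M]$. If $p\nmid M$ and $p>N+n$, then $f_0$ is $p$-integral modulo $t^N$. For such $p$, this extension agrees with the lattices $L_{p,m}/\Phi$.

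Beauville–Laszlo gluing at the remaining finitely many primes gives a line bundle over $H/\Phi$ with the prescribed generic fibre and completions. These bundles are compatible in $\Phi$ and define $L$.

### §5.2. Lines of weight $n$

Now let $d=0$ and $S=R$, so that $\Pi=\operatorname{Gal}(\overline F/F)$. The operators $\delta_\ell$ are defined at all roots of unity, as in 1.7. For $a$ prime to the order of $\zeta$, write
$$(a*f)_\zeta(t)=f_{\zeta^a}(at)^{a^{n-1}}.$$

**5.3. Lemma.** *The group of $f\in\widetilde P^\times$ with $\delta_\ell f=1$ for all $\ell$ is $\widehat{\mathbb Z}(n)$.*

*Proof.* At $\zeta=1$, the equations $a*f=f$ force $f$ to be a constant root of unity. Taking $a$ divisible by its order shows that it is $1$. So $f\in W$, say $f_\zeta=\zeta^{b(\zeta)}$. The equations $a*f=f$ say that $b(\zeta)\zeta^{\otimes n}$ depends only on the order $m$ of $\zeta$. The remaining equations say that these elements of $\mu_m^{\otimes n}$ are compatible. The converse is (2.3.1). $\square$

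**5.4. The cocycle of a line.** Let $L$ satisfy (A), and let $f\in\widetilde P^\times$ be the expansion of a generator of $L$ over $\prod_mP_m$. Each $\delta_\ell f$ is Galois invariant. By Lemma 5.3,
$$c_L(\sigma)=\sigma f/f$$
lies in $\widehat{\mathbb Z}(n)$. This cocycle does not depend on $f$. It is continuous, because it can be computed from constant terms.

**5.5. Theorem.** *The map $L\mapsto c_L$ is an isomorphism from the group of Habiro lines of weight $n$ to the group of continuous cocycles $\Pi\to\widehat{\mathbb Z}(n)$.*

Rescaling by $\widehat{\mathbb Z}(n)$ changes $c_L$ by an arbitrary coboundary. So this proves the first part of Theorem 1.9. The second part follows from the known comparison of $K_{2n-1}(F)\otimes\mathbb Z_\ell$ with $H^1(F,\mathbb Z_\ell(n))$. It is an isomorphism if $\ell$ is odd or $F$ is totally imaginary, and always has finite kernel and cokernel [Wei, VI.8–9].

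*Proof of surjectivity.* Let $c$ be a cocycle. Its $\ell$-part vanishes on inertia groups away from $\ell$, as there is no non-zero Frobenius-equivariant map $\mathbb Z_\ell(1)\to\mathbb Z_\ell(n)$.

At a prime $\mathfrak p\mid p$ of $R$, Theorem 3.6 gives $H^1(G,\mathbb Z_p(n))=H^1(\mathcal S)=\widehat R_{\mathfrak p}$. So the $p$-part of $c|_G$ is $\sigma\mapsto\sigma z-z$ for some $z\in\operatorname{Fil}^nA_{\rm cr}$ with $h=(1-\phi_n)z\in\widehat R_{\mathfrak p}$.

Construction 5.2 gives a line $L_c$ with cocycle $c$. It satisfies (D) with $D=(1-\phi/p^n)^{-1}h$, since the expression in (D) is then $g$.

For (A), the line $\delta_\ell L_c$ is rationally generated by $1$. So it suffices to show that $\delta_\ell\Psi$ is a unit of $\widehat H^{\rm ur}_m$ whenever $p\neq\ell$. If $\ell\mid m$, this is (5.2.2). If $\ell\nmid m$, the definition of $\Psi$ reduces us to showing that $\delta_\ell\Psi\in1+T^2B$ for $m=1$.

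Choose $\sigma\in G$ with $\chi(\sigma)=\ell$. Then $\ell^{n-1}\sigma g-g$ lies in $T^2B$, so it equals $\lambda(u)$ for some $u\in1+T^2B$. By (3.1.1), $u=(\ell*f_0)/f_0$. Applying $\sigma$ to (5.2.1) gives
$$\sigma\beta(g,\bar f)=\beta(g,\bar f)+(\sigma z-z)+t^{n-1}\log u.$$
By Proposition 3.7 this means, with $\zeta=\zeta_{p^k}$,
$$\sigma(\bar f_k)^{\ell^{n-1}}=\bar f_k\,\langle c(\sigma),\zeta\rangle\,\theta_k(u).$$
We also have $\sigma(\Psi_\zeta)=\langle c(\sigma),\zeta^\ell\rangle\Psi_{\zeta^\ell}$. By (2.3.1), it follows that $(\delta_\ell\Psi)_\zeta$ and $\iota_k(u)$ have the same constant term. By (3.2.1) they have the same $p^k$-th power. So they are equal, and by Galois invariance $\delta_\ell\Psi=u$.

*Proof of injectivity.* Suppose $c_L=0$, so that $1$ generates $L$ rationally. It suffices to show that $1$ generates $L$ over each $\widehat H_m$ with $p\nmid m$, at every prime $\mathfrak p\mid p$ of $R$.

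First let $m=1$. Take a generator $f$ as in (D), with expansions $f_k\in\widehat P_{p^k}^\times$. By (A),
$$u_a:=(a*f)/f\in1+TB\quad\text{for all }a\geq1\text{ prime to }p.$$
If $b$ is the linear coefficient of $f_0$, then $(a^n-1)b$ is integral. As $n<p-1$, so is $b$. Dividing $f$ by $1+bT$, we may assume $b=0$.

Put $h=(1-\phi/p^n)D$ and $g=ht^{1-n}+\lambda(f_0)$. By (D), $g\in T^{1-n}B$, and its leading coefficient $h$ is integral. Moreover $\lambda(u_a)=a^{n-1}g(q^a)-g(q)$. So for $k\geq1$ the element
$$\eta_k=\frac{f_k^{\,p}}{\psi^p(f_{k-1})\exp(p\,\iota_k(g))}\in F_{\mathfrak p}(\zeta_{p^k})[[t]]^\times$$
satisfies $a*\eta_k=\eta_k$ for all these $a$. This forces $\eta_k=1$:

- Taking $a\equiv1\bmod p^k$, $a>1$, shows that $\eta_k$ is a constant root of unity.
- Taking $a$ divisible by the order of its prime-to-$p$ part shows that this part is trivial.
- Its $p$-part is killed by all $a^n-1$, so it is trivial as well.

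Thus the constant terms $\bar f_k$ define an element $(g,\bar f)\in\mathcal T$. Define $z$ by (5.2.1), so that $(1-\phi_n)z=h$.

Suppose $\chi(\sigma)=a$ is a positive integer. Then $\sigma(\bar f_k)^{a^{n-1}}=\bar f_k\theta_k(u_a)$. By Proposition 3.7(b) and (c), $\sigma$ adds $t^{n-1}\log u_a$ to $\beta(g,\bar f)$. It adds the same element to $t^{n-1}\log f_0$, so $\sigma z=z$. Such $\sigma$ are dense in $G$, and $(\operatorname{Fil}^nA_{\rm cr})^G=0$. Hence $z=0$ and $h=0$.

Now (3.1.1) gives $f_0\in1+T^2B$. Dividing $f$ by this unit does not change $z$. So we may assume $f_0=1$ and $g=0$. Then $\beta(0,\bar f)=0$, so $\bar f=1$, and all $f_k$ equal $1$.

Finally, let $m$ be any integer prime to $p$, and $f$ a generator over $\widehat H_m$. By (A) for the primes dividing $m$, and the case just treated, $f^m\in\widehat H_m^\times$. As $p\nmid m$, the expansion of $f$ at order $m$ is itself a unit of $\widehat H_m$. Normalise $f$, for every $m$, so that this expansion is $1$.

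For $\ell\neq p$, the collection $\delta_\ell f$ is then a unit of $\widehat H_m$ with expansion $1$ at order $m$, so it is $1$. In particular, for $\zeta$ of order $m$ and $\xi$ of order $p^k$, the value $f_{\zeta\xi}$ lies in $\mu_m$ and depends only on $\zeta$ and $k$. As in Lemma 5.3, the function $\zeta\mapsto f_{\zeta\xi}$ is an element of $\prod_{\ell\neq p}\mathbb Z_\ell(n)$. It is $G$-invariant, hence trivial. So $f=1$. $\square$

**5.6. Comparison with the regulator and with [GSWZ].** Let $c$ represent the étale class of $\xi\in H^1_{\rm mot}(R,\mathbb Z(n))$. Construction 5.2 is then the proof of Theorem 4.2 written out in degree $1$:

- $h$ is the syntomic class of $\xi$, and $g$ represents $\operatorname{per}(h)$;
- $f_0$ is the gluing datum of Step 1;
- the roots $\bar f_k$ are the gluing data of Step 3.

So the line bundle underlying $L_c$ is $\operatorname{reg}(\xi)$, up to the sign convention for torsors. The element $D-z$ is fixed by $\phi_n$ and congruent to $D$ modulo $\operatorname{Fil}^n$. So $-D$ is the Bloch–Kato logarithm of $c$.

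Let $n=2$. The modules of [GSWZ, §1] are defined by three conditions. The series at $\zeta_m$ lie in $\varepsilon_m^{1/m}F[\zeta_m][[t]]$, for a Kummer class $\varepsilon_m$. At orders $m$ prime to $p$, local generators satisfy a Dwork condition with polar term $D_p/m^2t$. And $f(q^a)^af(q^{-1})$ lies in $\mathcal H_{R[1/a]}$ at orders prime to $a$.

The sections of $L_c$ satisfy these conditions with $\varepsilon_m=\rho_m(c)$ and $D_p=D$. The first two hold by construction. The third follows from (A) and from the computation in the surjectivity proof with $\chi(\sigma)=-1$. In this sense $L_c$ is the module of [GSWZ]; note that they normalise $\varepsilon_m$ by the square of the Chern class.

## §6. Quantisation over the Habiro ring

Let $n=2$, let $S$ be connected with fraction field $K$, and let $y_1,\dots,y_d\in S^\times$.

**6.1. Theorem.**

(a) *If $\sum_i\{x_i,y_i\}=0$ in $H^2_{\rm mot}(S,\mathbb Z(2))$, then $(y_1,\dots,y_d)$ has a Habiro quantisation.*

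(b) *If it has a Habiro quantisation, then $\sum_i\{x_i,y_i\}\in mK_2(K)$ for all odd $m$.*

*Proof of (a). Step 1: The rational module.* Choose compatible roots $x^{1/m}$ and $y^{1/m}$ in $\widetilde S$, with Kummer cocycles $\alpha,b\colon\Pi\to\widehat{\mathbb Z}(1)^d$. The symbol vanishes in continuous étale cohomology, and $H^2$ of the fundamental group injects into it. So there is a continuous cochain $c\colon\Pi\to\widehat{\mathbb Z}(2)$, with $\ell$-part coming from $\pi_1(S[1/\ell])$, such that
$$c(\sigma\tau)=c(\sigma)+\sigma c(\tau)-b(\sigma)\cdot\sigma\alpha(\tau).\tag{6.1.1}$$
For $w=(\zeta,X)$ of order $m$, put
$$e_\sigma(w)=\bigl\langle c(\sigma)-(X/\sigma x^{1/m})\cdot b(\sigma),\ \zeta\bigr\rangle,$$
where $X/\sigma x^{1/m}\in\mu_m^d$ is written additively. Equation (6.1.1) says that $e$ is a cocycle. It satisfies 5.2(a).

The vanishing of the de Rham class gives $\partial_i\log y_j=\partial_j\log y_i$. For $v\in\mathbb Z^d$, put
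$$Y_v=y^v\exp\Bigl(\sum_{j\geq2}\frac{t^{j-1}}{j!}(v\cdot\partial)^{j-1}\log y^v\Bigr)\in P_1^\times.$$
Locally in the complex topology, this is $\exp((\gamma^v\Sigma-\Sigma)/t)$ for a primitive $\Sigma$ of $\sum_i\log y_i\operatorname{dlog}x_i$. Hence $Y_{v+v'}=Y_v\,\gamma^v(Y_{v'})$.

Extend $Y_v$ to $\widetilde P$ by taking, at points of order $m$, the $m$-th root of $Y_v(mt)$ with constant term $y^{v/m}$. The action of $\mathbb Z^d$ extends by
$$(\gamma^vf)_{(\zeta,X)}=\exp(mt\,v\cdot\partial)\,f_{(\zeta,\zeta^vX)}.$$
Both $\sigma Y_v/Y_v$ and $e_\sigma/\gamma^ve_\sigma$ equal the image of $v\cdot b(\sigma)$ in $\mu_m$. So the commuting operators $\hat y^v=Y_v\gamma^v$ preserve $L_{\mathbb Q}$. At points of order $m$ we have $\hat y_i^{\,m}\equiv y_i\bmod t$.

*Step 2: The $p$-adic data.* Fix a component $\widehat S$. Let $x^\flat$, $y^\flat$ be given by the chosen roots, and consider only $p$-parts of cochains, so that $\alpha(\sigma)=a(\sigma)t$. For $v\in\mathbb Z_p^d$, define
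$$\Delta_v=t\sum_iv_i\log\frac{y_i}{[y_i^\flat]}+\sum_{j\geq2}\frac{t^j}{j!}(v\cdot\partial)^{j-1}(v\cdot\log y)\in\operatorname{Fil}^2A_{\rm cr}.$$
For integral $v$ this is $t\log(Y_v/[y^\flat]^v)$. Modulo $p^k$ it depends only on $v\bmod p^k$.

Write $\Delta_\sigma=\Delta_{a(\sigma)}$. Taylor's formula and the action of $\sigma$ on $[y_i^\flat]$ give
$$\Delta_{\sigma\tau}=\Delta_\sigma+\sigma\Delta_\tau+b(\sigma)\cdot\sigma\alpha(\tau).\tag{6.1.2}$$
From $\partial_i\phi=p\phi\partial_i$ we get
$$(1-\phi_2)\Delta_\sigma=I_\sigma:=\sum_{j\geq1}\frac{t^j}{j!}\bigl(a(\sigma)\cdot\partial\bigr)^{j-1}\bigl(a(\sigma)\cdot\lambda(y)\bigr).$$

The form $\omega=\sum_i\lambda(y_i)\operatorname{dlog}x_i$ is closed, so it has a class in $H^1_{\rm dR}(\widehat S)\subseteq H^2(\mathcal S)$. Applying $\sigma-1$ to its primitive in $A_{\rm cr}\langle V\rangle$ with constant term $0$ gives $-I_\sigma$. By (6.1.2), its image under $\operatorname{FM}$ is therefore $\pm[b\cup\alpha]$. This is zero by (6.1.1).

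By Theorem 3.6, $\omega=dh$ for some $h\in\widehat S$. Then $I_\sigma=\sigma h-h$. Choose $z\in\operatorname{Fil}^2A_{\rm cr}$ with $(1-\phi_2)z=h$. The cochain $\sigma z-z-\Delta_\sigma$ takes values in $\mathbb Z_p(2)$ and satisfies (6.1.1), so it differs from $c$ by a cocycle.

By Theorem 3.6 again, every cocycle has the form $\sigma z_0-z_0$ with $(1-\phi_2)z_0\in H^0_{\rm dR}(\widehat S)$. After changing $z$, and changing $h$ by a constant, we have
$$\sigma z-z=\Delta_\sigma+c(\sigma).\tag{6.1.3}$$
For $\sigma\in G_k$ we have $\Delta_\sigma\equiv0\bmod p^k$, so 5.2(b) holds. Let $M$ be the line bundle given by Construction 5.2.

*Step 3: The operators are integral.* We must show that $Q=Y_v\,\gamma^v(\Psi)/\Psi$ is a unit of $\widehat H_m^{\rm ur}$ for all $p\nmid m$.

Let $m=1$. The expansion of $Q$ at $q=1$ is $u=Y_v\gamma^v(f_0)/f_0$. Since $\lambda(Y_v)=(\gamma^v-1)(h/t)$, we have
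$$\lambda(u)=(\gamma^v-1)g\in B.$$
Modulo $t^2$, the element $u\equiv y^v(1+\frac t2(v\cdot\partial)\log y^v)$ is an integral unit. So $u\in B^\times$ by (3.1.1).

By (3.2.1), the series $Q_{w_k}$ and $\iota_k(u)$ have the same $p^k$-th power. To compare constant terms, choose $\sigma$ with $(v,\sigma)\in\widetilde G_k$ and put $\zeta=\zeta_{p^k}$. Consider the two elements
$$(\gamma^vg,\ \sigma\bar f_k)\qquad\text{and}\qquad\bigl(\gamma^vg,\ \bar f_k\,\theta_k(u)\,y^{-v/p^k}\langle c(\sigma),\zeta\rangle\bigr)$$
of $\mathcal T_k$. By (3.8.1), $\beta$ sends the first to $\sigma z+t\log\gamma^vf_0$. By Proposition 3.7(b), it sends the second to $z+\Delta_v+c(\sigma)+t\log\gamma^vf_0$. These agree modulo $p^k$ by (6.1.3), so the two elements are equal.

On the other hand, $\sigma w_k=(\zeta,\zeta^vx^{1/p^k})$ and $e_\sigma(\sigma w_k)=\langle c(\sigma),\zeta\rangle$. So $(\gamma^v\Psi)_{w_k}$ has constant term $\sigma(\bar f_k)/\langle c(\sigma),\zeta\rangle$. It follows that $Q_{w_k}$ has constant term $\theta_k(u)$. By Galois invariance, $Q=u$ at all points of $p$-power order.

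For general $m$ prime to $p$, we have $Q^m=\psi^m(u)$. So the expansion of $Q$ at order $m$ is that of a unit $Q'\in\widehat H_m^{\rm ur}$. The collection $\eta=Q/Q'$ takes values in $\mu_m$ and equals $1$ at order $m$.

Now $\delta_pQ=\gamma^v(\delta_p\Psi)/\delta_p\Psi$ and $\delta_pQ'=\exp(p\lambda Q')$. By (5.2.2), both have constant terms congruent to $1$ modulo $\pi$. Hence $\delta_p\eta=1$, and $\eta=1$ by induction on $k$.

So the $\hat y^v$ preserve all local lattices and act on $M$. The identity $\hat y_i^{\,m}=y_i$ on $M/\Phi_m$ can be checked rationally, where we saw it in Step 1.

*Proof of (b).* We may assume that $m$ is a power of an odd prime $p$. Put $K'=K(\mu_m)$. The base change of $M/\Phi_m$ along $S[\zeta_m]\to K'$ has dimension $m^d$. The operators $X_i$ and $\hat y_i$ make it a module over $\bigotimes_i(x_i,y_i)_{\zeta_m}$, a central simple algebra of dimension $m^{2d}$. So this algebra splits, and the symbol vanishes in $H^2(K',\mu_m^{\otimes2})$.

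By the Merkurjev–Suslin theorem, $K_2(K)/m=H^2(K,\mu_m^{\otimes2})$. It remains to show that restriction to $K'$ is injective on this group.

Let $\Gamma=\operatorname{Gal}(K'/K)$. Its Sylow $p$-subgroup acts faithfully on both $\mu_m$ and $\mu_m^{\otimes2}$, through a group $1+p^i\mathbb Z/m$ with $i\geq1$. As $p$ is odd, the norm map is onto the invariants. So both modules are cohomologically trivial. In particular, there is a resolution $0\to Q_1\to Q_0\to\mu_m\to0$ by projective $\mathbb Z[\Gamma]$-modules [Ser, Chapter IX].

Tensoring with $K'^\times$ gives an exact sequence
$$0\to\mu_m^{\otimes2}\to K'^\times\otimes Q_1\to K'^\times\otimes Q_0\to H^1(K',\mu_m^{\otimes2})\to0.$$
Its first three terms are cohomologically trivial, hence so is the last. Thus $H^2(\Gamma,\mu_m^{\otimes2})$ and $H^1(\Gamma,H^1(K',\mu_m^{\otimes2}))$ vanish. The Hochschild–Serre spectral sequence gives the injectivity. $\square$

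**6.2. Example.** Let $K$ be the function field of a curve over a number field. Consider a representation of a knot group in $\mathrm{SL}_2(K)$ that is diagonal on the boundary torus, with longitude eigenvalue $\mathsf l$ and non-constant meridian eigenvalue $\mathsf m$. Then $2\{\mathsf l,\mathsf m\}=0$ in $K_2(K)$ [CCGLS, §4].

Put $x=\mathsf m^2$ and $y=\mathsf l$. The field $K$ has a model $S$ that is étale over $\mathbb Z[1/6,x^{\pm1}]$, and after shrinking it we have $\{x,y\}=0$ in $H^2_{\rm mot}(S,\mathbb Z(2))$. So the curve has a Habiro quantisation over a dense open subset.

## Appendix A. The fracture square for $\mathbb G_m$

*Proof of Lemma 2.4.* The square is a limit, over $M$ and $N$, of finite-level squares. In these, $H$ is replaced by $H/(q^M-1)^N$, and $H_m^\circ$ by $H_m^\circ/\Phi_m^N$ with $m\mid M$.

After inverting $M$, both vertical arrows of a finite-level square become equivalences. So it suffices to prove that
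$$R\Gamma_{V(p)}(\Lambda,\mathbb G_m)\longrightarrow R\Gamma_{V(p)}(\widehat\Lambda,\mathbb G_m)$$
is an equivalence for $\Lambda=H/\Phi$ and every prime $p$.

We check this on stalks along $V(p)$. Let $O$ and $O'$ be corresponding strict henselisations of $\Lambda$ and $\widehat\Lambda$. They are noetherian, $p$-torsion free, henselian along $p$, and have the same $p$-completion. The stalks for $\Lambda$ are
$$O[1/p]^\times/O^\times\qquad\text{and}\qquad H^i(O[1/p],\mathbb G_m)\quad(i\geq1).$$

The first group is unchanged by $p$-completion. Indeed, $O[1/p]\cap\widehat O=O$, and any unit of $\widehat O[1/p]$ can be approximated, together with its inverse, by elements of $O[1/p]$.

The reduction of $O[1/p]$ is a finite product of rings $(O/\Phi_m)[1/p]$, with $O/\Phi_m$ regular local. So its Picard group vanishes. Its higher $\mathbb G_m$-cohomology is torsion [Gro, Proposition 1.4], and hence agrees with $\mu_\infty$-cohomology in degrees $\geq2$. The same holds for $O'$.

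Finally, by the theorem of Gabber and Fujiwara [Fuj, Corollary 6.6.4], the torsion étale cohomology of $O[1/p]$ depends only on the $p$-completion of $O$. $\square$

## References

[BG] T. Bouis, Q. Gazda, *The cyclosyntomic regulator of a number field*, arXiv:2602.21894.

[CCGLS] D. Cooper, M. Culler, H. Gillet, D. Long, P. Shalen, *Plane curves associated to character varieties of 3-manifolds*, Invent. Math. 118 (1994).

[CN] P. Colmez, W. Nizioł, *Syntomic complexes and $p$-adic nearby cycles*, Invent. Math. 208 (2017).

[Dod] C. Dodd, *The $p$-cycle of holonomic D-modules and quantization of exact algebraic Lagrangians*, arXiv:1510.05734.

[Fon] J.-M. Fontaine, *Le corps des périodes $p$-adiques*, Astérisque 223 (1994).

[Fuj] K. Fujiwara, *Theory of tubular neighborhood in étale topology*, Duke Math. J. 80 (1995).

[Gab] O. Gabber, *Affine analog of the proper base change theorem*, Israel J. Math. 87 (1994).

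[Gei] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).

[Gro] A. Grothendieck, *Le groupe de Brauer II*, in *Dix exposés sur la cohomologie des schémas*, 1968.

[GS] S. Gukov, P. Sułkowski, *A-polynomial, B-model, and quantization*, arXiv:1108.0002.

[GSWZ] S. Garoufalidis, P. Scholze, C. Wheeler, D. Zagier, *The Habiro ring of a number field*, arXiv:2412.04241.

[GW] S. Garoufalidis, C. Wheeler, *Explicit classes in Habiro cohomology*, arXiv:2505.19885.

[Kat1] K. Kato, *On $p$-adic vanishing cycles (application of ideas of Fontaine–Messing)*, Adv. Stud. Pure Math. 10 (1987).

[Kat2] K. Kato, *The explicit reciprocity law and the cohomology of Fontaine–Messing*, Bull. Soc. Math. France 119 (1991).

[Kon] M. Kontsevich, *Holonomic D-modules and positive characteristic*, arXiv:1010.2908.

[KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, Commun. Number Theory Phys. 5 (2011).

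[Kur] M. Kurihara, *A note on $p$-adic étale cohomology*, Proc. Japan Acad. Ser. A 63 (1987).

[Ser] J.-P. Serre, *Local fields*, Springer, 1979.

[Tsu] T. Tsuji, *$p$-adic étale cohomology and crystalline cohomology in the semi-stable reduction case*, Invent. Math. 137 (1999).

[Wag] F. Wagner, *$q$-Hodge complexes over the Habiro ring*, arXiv preprint, October 2025.

[Wei] C. Weibel, *The $K$-book*, American Mathematical Society, 2013.
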